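\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{ques}[theorem]{Open Question}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\phi}{\varphi}
\newcommand{\A}{{\tt A}}
\newcommand{\B}{{\tt B}}
\newcommand{\emp}{\oslash}
\newcommand{\SL}{{\sf SL}_2}
\newcommand{\gd}[2]{\langle #1\rangle_{#2}}
\newcommand{\sspl}[4]{\big(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\big)}

\title{From Inverses to Independent Systems of Word Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give two constructions of independent systems of constant-free word
equations. The first yields three independent equations in three unknowns with
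a common non-periodic solution. This refutes a conjecture of Culik and
Karhum\"aki from 1983. The second yields, for every $n\geq 4$, an independent
system of $\binom{n-2}{\lfloor (n-2)/2\rfloor}$ equations in $n$ unknowns. So
the size of independent systems has no polynomial bound. The earlier lower
bounds were of order $n^4$ for free monoids and $n^3$ for free semigroups. Our
systems work in both settings.

In both constructions we treat strings, via Markov coding, as the non-negative
elements of a group. We design the equations in the group, using inverses, and
then arrange that every inverse is absorbed.
\end{abstract}

\maketitle

\section{Introduction}

We study how many word equations in a given number of unknowns one can write
down so that none of them follows from the others. A system with this property
is called \emph{independent}.

Every independent system in finitely many unknowns is finite. This is
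Ehrenfeucht's Conjecture, proved by Albert and Lawrence \cite{AL85} and by Guba
\cite{Guba}. One embeds the strings in an algebraic structure to which the
Hilbert Basis Theorem applies. The argument gives no bound in terms of the
number of unknowns, and the possible sizes have remained poorly understood. We
settle two questions about them.

The first concerns three unknowns. Culik and Karhum\"aki \cite{CK} conjectured
that an independent system in three unknowns that has a non-periodic solution
consists of at most two equations. Harju and Nowotka \cite{HN} showed that the
equations of a counterexample must be balanced. Saarela \cite{Saa} and Holub
and \v Zemli\v cka \cite{HZ} bounded the size of a system in terms of the
lengths of its equations. Nowotka and Saarela \cite{NS} obtained the constant
bound $17$. We show that the conjecture is false (Theorem~\ref{three}).

The second question is whether the size of an independent system in $n$
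unknowns can be exponential in $n$, or indeed more than polynomial. The best
lower bounds that I know of are due to Karhum\"aki and Plandowski \cite{KP}.
They are of order $n^4$ for free monoids and of order $n^3$ for free
semigroups. See also \cite{KS}. We obtain a lower bound of order $2^n/\sqrt n$
for both (Theorem~\ref{main}).

\begin{rem}
We do not decide whether the size is bounded by \emph{some} function of $n$ for
$n\geq4$. See Open Question~\ref{bounded}.
\end{rem}

\subsection{Strings inside a Group}
Albert Visser \cite{Visser} studies \emph{Markov
coding}, which identifies the binary strings with the non-negative matrices in
$\SL(\mathbb Z)$. Two features of his treatment have parallels here. He proves facts about
strings by moving to the ambient group, computing there with inverses, and
checking that the outcome is non-negative. And he stores data in
\emph{container strings}, as tallies $\A^j$ between occurrences of a marker
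$\B$.

In a group, large independent systems are cheap. A commutator vanishes as soon
as one of its arguments does, so iterated commutators express long
disjunctions; compare \cite{AL86}. A word equation may not contain inverses.
What we add is a way to keep the effect of commutators while getting rid of the
inverses: we give the markers tallies long enough to absorb them. Only the
group laws are used in these computations, so the free group would serve as
well as $\SL(\mathbb Z)$.

\subsection{Note on Terminology}
A \emph{word} will always be a product of unknowns. The values of the unknowns
are called \emph{strings}. We use Latin letters for words and Greek letters for
strings.

\subsection{Desiderata}
The constructions are shaped by the following demands.
\begin{itemize}
\item \emph{No witnesses:} A disjunction of word equations can be expressed by
a single equation with the help of extra unknowns; see \cite{KMP}. This does
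not give large independent systems, since each disjunction needs its own values
for the extra unknowns. We need many disjunctions that share all their
unknowns.
\item \emph{No empty values:} All assignments that we exhibit give non-empty
values to the unknowns. Thus our theorems hold for free semigroups as well as
for free monoids.
\end{itemize}

\section{Basics}

This section fixes the definitions and collects three elementary facts.

\subsection{Markov Coding}
Let $\A:=\sspl1101$ and $\B:=\sspl1011$. The monoid $\SL(\mathbb N)$ of
non-negative integer matrices with determinant $1$ is freely generated by $\A$
and $\B$. This goes back to Nielsen \cite{Nielsen} and was put to
metamathematical use by Markov \cite{Markov}; see \cite{Visser}. A
\emph{string} is an element of $\SL(\mathbb N)$. The identity matrix $\emp$ is
the empty string, and $|\alpha|$ is the number of letters of $\alpha$. Since
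the strings lie in the group $\SL(\mathbb Z)$, any identity between strings
that we derive by computing in the group is an identity of strings, letter by
letter.

\begin{lem}\label{code}
Let $\phi$ be a morphism from strings to strings with $|\phi(\A)|=|\phi(\B)|$.
\begin{enumerate}[i.]
\item If $\phi(\A)\neq\phi(\B)$, then $\phi$ is injective.
\item If $\phi(\A)=\phi(\B)$, then $\phi(\alpha)$ depends only on $|\alpha|$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), cut $\phi(\alpha)$ into blocks of length $|\phi(\A)|$. Item (ii) is
immediate.
\end{proof}

\begin{lem}[Telescope]\label{tele}
For $\gamma,\alpha_1,\dots,\alpha_T$ in $\SL(\mathbb Z)$, we have
\[ \prod_{t=1}^{T}\gamma^{1-t}\alpha_t\gamma^{t}
   =\alpha_1\cdots\alpha_T\,\gamma^T. \]
\end{lem}

\begin{proof}
The factor $\gamma^t$ that ends the $t$-th term cancels the factor
$\gamma^{-t}$ that begins the next one.
\end{proof}

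\subsection{Equations, Solutions, Independence}
An \emph{equation} is a pair of words, written $u=v$. It contains no constants.
An \emph{assignment} $h$ sends unknowns to strings, and is extended
multiplicatively to words. We define:
\begin{itemize}
\item $h$ \emph{solves} $u=v$ iff $h(u)=h(v)$.
\item $h$ is \emph{periodic} iff all its values are powers of one string.
\item $h$ is \emph{non-erasing} iff none of its values is $\emp$.
\item A system of equations is \emph{independent} iff, for each of its
equations, some assignment solves all the others but not that one.
Equivalently, no proper subsystem has the same solutions.
\end{itemize}
Working with two letters loses nothing, since every finitely generated free
monoid embeds in $\SL(\mathbb N)$.

All our assignments will send two distinguished unknowns $x$ and $y$ to $\A$
and $\B$ respectively. Since $\A\B\neq\B\A$, such assignments are non-periodic.

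\section{Three Unknowns}

In this section we refute the conjecture of Culik and Karhum\"aki.

\subsection{Heuristics}
Nowotka and Saarela \cite{NS} found an equation, with constants and one
unknown, that has exactly three solutions. Our construction grew out of their
example, which I read as saying that two elements of the group commute. They
commute for three different reasons. At the first solution one of the elements
is the identity. At the second they are powers of a common element. At the
third they are equal.

On this reading, the third solution can be moved along a progression
$\gamma\pi,\gamma^2\pi,\dots$ while the first two stay fixed. The progression
starts at the second solution $\pi$, and it is itself cut out by an equation
that the first solution fails. Two of the moved equations, together with the
equation of the progression, form our system.

\subsection{From Commutators to Equations}
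The unknowns are $x$, $y$, $z$. We use the following abbreviations for words.
\[ p:=xxxyx,\qquad g:=p\,x\,p\,y,\qquad f:=x\,p\,y\,p,\qquad s:=z\,x\,z\,y\,z. \]
Note that $gp$ and $pf$ are the same word. Our equations are:
\begin{enumerate}
\item[${\sf e}_0$.] $g\,z=z\,f$
\item[${\sf e}_k$.] $s\,f^k\,x\,z\,y\,g^k\,p=g^k\,p\,x\,z\,y\,g^k\,s$, \ for $k\geq1$.
\end{enumerate}

For a string $\zeta$, let $h_\zeta$ send $x,y,z$ to $\A,\B,\zeta$. We say that
$\zeta$ solves an equation if $h_\zeta$ does. We put:
\begin{itemize}
\item $\pi:=\A^3\B\A$ and $\gamma:=\pi\A\pi\B$. These are the values of $p$ and
$g$. The value of $f$ is $\pi^{-1}\gamma\pi$.
\item $\sigma(\zeta):=\zeta\A\zeta\B\zeta\,\pi^{-1}$.
\item $\tau_k(\zeta):=\gamma^k\pi\A\zeta\B\gamma^k$.
\end{itemize}

\begin{lem}\label{comm}
\begin{enumerate}[i.]
\item $\zeta$ solves ${\sf e}_0$ iff $\gamma$ and $\zeta\pi^{-1}$ commute.
\item For $k\geq1$, $\zeta$ solves ${\sf e}_k$ iff $\sigma(\zeta)$ and
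$\tau_k(\zeta)$ commute.
\end{enumerate}
\end{lem}

\begin{proof}
Ad (i): the equation says $\gamma\zeta=\zeta\pi^{-1}\gamma\pi$. Multiply by
$\pi^{-1}$ on the right.

Ad (ii): the value of $s$ is $\sigma(\zeta)\pi$ and the value of $f^k$ is
$\pi^{-1}\gamma^k\pi$. So the two sides of ${\sf e}_k$ have the values
$\sigma(\zeta)\tau_k(\zeta)\pi$ and $\tau_k(\zeta)\sigma(\zeta)\pi$.
\end{proof}

\begin{lem}\label{line}
For every $j\geq0$, the string $\gamma^j\pi$ solves ${\sf e}_0$. The string
$\A$ does not.
\end{lem}

\begin{proof}
The first claim follows from Lemma~\ref{comm}(i). Under $h_\A$, the left-hand
side of ${\sf e}_0$ begins with $\A^3\B$ and the right-hand side begins with
$\A^5$.
\end{proof}

\begin{lem}\label{spor}
Let $k\geq1$.
\begin{enumerate}[i.]
\item The strings $\A$, $\pi$ and $\gamma^k\pi$ solve ${\sf e}_k$.
\item If $j\geq1$ and $j\neq k$, then $\gamma^j\pi$ does not solve ${\sf e}_k$.
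\end{enumerate}
\end{lem}

\begin{proof}
We use Lemma~\ref{comm}(ii). For $j\geq0$, put $\nu_j:=\pi\A\gamma^j\pi\B$. Then
\[ \sigma(\gamma^j\pi)=\gamma^j\nu_j\gamma^j
   \quad\text{and}\quad
   \tau_k(\gamma^j\pi)=\gamma^k\nu_j\gamma^k. \]

Ad (i): we have $\sigma(\A)=\emp$. Since $\nu_0=\gamma$, we have
$\sigma(\pi)=\gamma$ and $\tau_k(\pi)=\gamma^{2k+1}$. Finally,
$\sigma(\gamma^k\pi)=\tau_k(\gamma^k\pi)$.

Ad (ii): suppose that $\gamma^j\nu_j\gamma^j$ and $\gamma^k\nu_j\gamma^k$
commute. Let $d:=|j-k|>0$. Cancelling $\gamma^{\min(j,k)}$ at both ends, we find
\[ \nu_j\,\gamma^{j+k}\,\nu_j\,\gamma^d=\gamma^d\,\nu_j\,\gamma^{j+k}\,\nu_j. \]
Since $j\geq1$, the left-hand side begins with $\pi\A\pi\A$. The right-hand side
begins with $\gamma=\pi\A\pi\B$. This is a contradiction.
\end{proof}

\begin{theorem}\label{three}
The system $\{{\sf e}_0,{\sf e}_1,{\sf e}_2\}$ in the unknowns $x,y,z$ is
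independent and has a non-periodic solution. All of this is witnessed by
non-erasing assignments.
\end{theorem}

\begin{proof}
Lemmas~\ref{line} and \ref{spor} give the following table, where $+$ means that
$\zeta$ solves the equation.
\[
\begin{array}{|l||c|c|c|}\hline
\zeta & {\sf e}_0 & {\sf e}_1 & {\sf e}_2\\ \hline\hline
\pi & + & + & +\\ \hline
\A & - & + & +\\ \hline
\gamma^2\pi & + & - & +\\ \hline
\gamma\pi & + & + & -\\ \hline
\end{array}
\]
The first row provides the non-periodic solution. The other rows establish
independence.
\end{proof}

In our example, $x$ and $y$ behave as constants. Appendix~\ref{one} shows that
no example of this kind has four equations.

\begin{ques}
Is there an independent system of four equations in three unknowns?
\end{ques}

\section{Guarded Strings as Intermediary}\label{guarded}

We reach the exponential lower bound in two stages. In this section we work
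with strings whose letters can be switched on and off, and we express
disjunctions by equations between them. In Section~\ref{realise} we turn these
into word equations.

\subsection{Heuristics}
The systems of Karhum\"aki and Plandowski rest on an equation that expresses,
without witnesses, a disjunction of four conditions. This is where the exponent
$4$ comes from. We want disjunctions of any length, so we look for an operation
that adds one disjunct to a given equation.

Let the new condition be $\epsilon=0$, where $\epsilon$ is $0$ or $1$. We code
the letter $\A$ by a block $\omega$, consisting of a marker between two
tallies. We code the letter $\B$ by $\A^\epsilon\omega\A^{-\epsilon}$. If
$\epsilon=1$, the coding is faithful and the old equation keeps its meaning. If
$\epsilon=0$, the two letters get the same code and the old equation becomes
true.

We use conjugation because it also treats absent letters correctly. If a letter
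$\B$ is switched off, its block disappears and the conjugators cancel. So the
conjugators need not know whether the letter is present.

To remove the inverse, we replace $\A^{-\epsilon}$ by $\A^{k-\epsilon}$. This
leaves a surplus $\A^k$ at every place, also at the places where the letter is
absent. But for that very reason the accumulated surplus at the $t$-th place is
known in advance. We undo it by moving the marker of the $t$-th block to the
left, inside its own tally.

\subsection{Guarded Strings and Tests}
Fix numbers $m$ and $k$ with $1\leq k<m$. We define:
\begin{itemize}
\item A \emph{state} is a $k$-element subset $S$ of $\{1,\dots,m\}$.
\item For $1\leq i\leq m$, let $\chi_i(S)$ be $1$ if $i\in S$, and $0$
otherwise. A \emph{guard} is one of the functions $\chi_1,\dots,\chi_m$ or one
of the constant functions $\mathbf0$, $\mathbf1$.
\item A \emph{guarded string} of \emph{size} $T$ is a sequence
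$U=(c_1,\xi_1)\dots(c_T,\xi_T)$, where each $c_t$ is $\A$ or $\B$ and each
$\xi_t$ is a guard. Its \emph{value} at $S$ is the string
\[ U(S):=c_1^{\xi_1(S)}\cdots c_T^{\xi_T(S)}. \]
\item A \emph{test} is a pair $(U,V)$ of guarded strings such that
$|U(S)|=|V(S)|$ for all states $S$. It \emph{holds at} $S$ iff $U(S)=V(S)$.
\end{itemize}

For a string $\alpha$ and a guard $\xi$, we write $\gd\alpha\xi$ for the
guarded string obtained by giving every letter of $\alpha$ the guard $\xi$.
Since guards only take the values $0$ and $1$, its value at $S$ is
$\alpha^{\xi(S)}$.

Appending $(\A,\mathbf0)$ to a guarded string does not change its values. So we
can \emph{pad} a guarded string to any larger size.

\subsection{Adding a Disjunct}

\begin{theorem}\label{switch}
Let $(U,V)$ be a test and let $1\leq r\leq m$. There is a test $(U',V')$ that
holds at a state $S$ iff $r\notin S$ or $(U,V)$ holds at $S$.
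\end{theorem}

\begin{proof}
We pad $U$ and $V$ to a common size $T\geq1$. Put $\gamma:=\A^k$ and
$\omega:=\A^{kT}\B\A$. For $\epsilon\in\{0,1\}$, let $\phi_\epsilon$ be the
morphism with
\[ \phi_\epsilon(\A):=\omega,\qquad
   \phi_\epsilon(\B):=\A^\epsilon\omega\A^{-\epsilon}
   =\A^{kT+\epsilon}\B\A^{1-\epsilon}. \]
These images are strings of length $kT+2$. They are equal iff $\epsilon=0$.

For $1\leq t\leq T$, the element
\[ \omega_t:=\gamma^{1-t}\omega\gamma^{t-1}=\A^{k(T-t+1)}\B\A^{1+k(t-1)} \]
is a string. Let $Y:=\gd\A{\chi_r}$, and let $Z$ be the concatenation of the
$\gd\A{\chi_i}$ for $i\neq r$. Say $U=(c_1,\xi_1)\dots(c_T,\xi_T)$. We define
$U':=F_1\dots F_T$, where
\[ F_t:=\begin{cases}
\gd{\omega_t}{\xi_t}\,Y\,Z&\text{if }c_t=\A,\\
Y\,\gd{\omega_t}{\xi_t}\,Z&\text{if }c_t=\B.
\end{cases} \]
We define $V'$ from $V$ in the same way.

Consider a state $S$ and let $\epsilon:=\chi_r(S)$. We have $Y(S)=\A^\epsilon$.
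Since $S$ has exactly $k$ elements, we have $Z(S)=\A^{k-\epsilon}$. We claim
that
\[ F_t(S)=\gamma^{1-t}\,\phi_\epsilon\big(c_t^{\xi_t(S)}\big)\,\gamma^t. \]
There are three cases.
\begin{itemize}
\item If $\xi_t(S)=0$, both sides are $\gamma$.
\item If $\xi_t(S)=1$ and $c_t=\A$, then
$F_t(S)=\omega_t\gamma=\gamma^{1-t}\omega\gamma^t$.
\item If $\xi_t(S)=1$ and $c_t=\B$, then, since $\gamma$ commutes with $\A$,
\[ F_t(S)=\A^\epsilon\,\gamma^{1-t}\omega\gamma^{t-1}\,\A^{k-\epsilon}
   =\gamma^{1-t}\,\A^\epsilon\omega\A^{-\epsilon}\,\gamma^t. \]
\end{itemize}
By Lemma~\ref{tele}, it follows that
\[ U'(S)=\phi_\epsilon(U(S))\,\gamma^T
   \quad\text{and, likewise,}\quad
   V'(S)=\phi_\epsilon(V(S))\,\gamma^T. \]
Since $|U(S)|=|V(S)|$, these strings have the same length. So $(U',V')$ is a
test. If $\epsilon=0$, they are equal by Lemma~\ref{code}(ii). If $\epsilon=1$,
they are equal iff $U(S)=V(S)$, by Lemma~\ref{code}(i).
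\end{proof}

\begin{theorem}\label{tests}
For every set $\mathcal X$ of states, there is a test that holds precisely at
the states in $\mathcal X$.
\end{theorem}

\begin{proof}
Consider a state $R$. The test $(\gd\A{\mathbf1},\gd\B{\mathbf1})$ holds
nowhere. Starting from it, we apply Theorem~\ref{switch} successively for each
$r$ in $R$. The resulting test $(U_R,V_R)$ holds at $S$ iff $R\not\subseteq S$.
As $R$ and $S$ both have $k$ elements, this says that $S\neq R$.

If $(U,V)$ and $(U^\ast,V^\ast)$ are tests, then so is $(UU^\ast,VV^\ast)$.
Since $|U(S)|=|V(S)|$, it holds at $S$ iff both given tests do. So we can take
the concatenation of the tests $(U_R,V_R)$ for $R\notin\mathcal X$.
\end{proof}

\section{From Guarded Strings to Equations}\label{realise}

It is easy to turn a test into an equation if we spend two unknowns on each
guard $\chi_i$, with values $\A^{\chi_i(S)}$ and $\B^{\chi_i(S)}$. This already
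gives an exponential bound for free monoids. With a second use of the Telescope
Lemma, we get by with one unknown per guard, and we avoid empty values.

\subsection{One Unknown per Guard}
We keep $m$ and $k$ fixed, and we also fix $T\geq2$. The unknowns are
$x,y,z_1,\dots,z_m$. We define the strings
\[ \delta:=\A\B\B,\qquad\gamma:=\delta^T,\qquad\mu:=\A\B\,\delta^{T-1}\B. \]
Both $\gamma$ and $\mu$ have length $3T$. They are different, since $\gamma$
begins with $\A\B\B$ and $\mu$ begins with $\A\B\A$.

For each state $S$, we define the assignment $h_S$ by
\[ h_S(x):=\A,\qquad h_S(y):=\B,\qquad h_S(z_i):=\B\,\delta^{(T-1)\chi_i(S)}. \]
It is non-erasing and non-periodic.

\begin{theorem}\label{real}
Let $(U,V)$ be a test, where $U$ and $V$ have size at most $T$. There is an
equation that is solved by $h_S$ iff $(U,V)$ holds at $S$.
\end{theorem}

\begin{proof}
To each guard $\xi$ we assign a word $w_\xi$, as follows:
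\[ w_{\chi_i}:=z_i,\qquad w_{\mathbf0}:=y,\qquad w_{\mathbf1}:=y\,(xyy)^{T-1}. \]
In all cases, $h_S(w_\xi)=\B\,\delta^{(T-1)\xi(S)}$. We put $w_\xi$ in two
contexts, setting $d_\xi:=x\,y\,w_\xi$ and $e_\xi:=x\,w_\xi\,y$. We find:
\begin{itemize}
\item If $\xi(S)=0$, then $h_S(d_\xi)=h_S(e_\xi)=\delta$.
\item If $\xi(S)=1$, then $h_S(d_\xi)=\gamma$ and $h_S(e_\xi)=\mu$.
\end{itemize}

We pad $U$ and $V$ to size exactly $T$. Say $U=(c_1,\xi_1)\dots(c_T,\xi_T)$. We
define the word $u:=u_1\cdots u_T$, where
\[ u_t:=\begin{cases}
d_{\xi_t}^{\,T}&\text{if }c_t=\A,\\
d_{\xi_t}^{\,T-t}\,e_{\xi_t}\,d_{\xi_t}^{\,t-1}&\text{if }c_t=\B.
\end{cases} \]
We define $v$ from $V$ in the same way.

Let $\psi$ be the morphism with $\psi(\A):=\gamma^{T-1}$ and
$\psi(\B):=\gamma^{T-2}\mu$. It is injective by Lemma~\ref{code}(i). We claim
that
\[ h_S(u_t)=\gamma^{1-t}\,
   \Big(\gamma\,\psi\big(c_t^{\xi_t(S)}\big)\,\gamma^{-1}\Big)\,\gamma^t. \]
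Indeed:
\begin{itemize}
\item If $\xi_t(S)=0$, both sides are $\delta^T=\gamma$.
\item If $\xi_t(S)=1$ and $c_t=\A$, both sides are $\gamma^T$.
\item If $\xi_t(S)=1$ and $c_t=\B$, both sides are
$\gamma^{T-t}\mu\gamma^{t-1}$.
\end{itemize}
By Lemma~\ref{tele}, it follows that
\[ h_S(u)=\gamma\,\psi(U(S))\,\gamma^{T-1}
   \quad\text{and, likewise,}\quad
   h_S(v)=\gamma\,\psi(V(S))\,\gamma^{T-1}. \]
So $h_S$ solves $u=v$ iff $U(S)=V(S)$.
\end{proof}

\subsection{Exponential Independent Systems}
We write $b(n):=\binom{n-2}{\lfloor (n-2)/2\rfloor}$. By Stirling's formula,
$b(n)$ is of order $2^n/\sqrt n$.

\begin{theorem}\label{main}
Let $n\geq4$.
\begin{enumerate}[i.]
\item There is a set $\mathcal H$ of $b(n)$ non-erasing, non-periodic
assignments to $n$ unknowns such that every subset of $\mathcal H$ is the set
of solutions in $\mathcal H$ of a single equation.
\item There is an independent system of $b(n)$ equations in $n$ unknowns. Its
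independence is witnessed by non-erasing assignments, and every proper
subsystem has a non-periodic solution.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $m:=n-2$ and $k:=\lfloor m/2\rfloor$. Then $1\leq k<m$, and there are
$b(n)$ states. For each of the finitely many sets of states, choose a test as
in Theorem~\ref{tests}. Let $T\geq2$ bound the sizes of all guarded strings in
these tests. Let $\mathcal H$ consist of the assignments $h_S$ for this $T$.
These are pairwise distinct, and (i) follows from Theorem~\ref{real}.

For each state $R$, item (i) provides an equation that is solved by $h_S$ iff
$S\neq R$. These equations form the system for (ii): the assignment $h_R$
solves all of them except the one for $R$.
\end{proof}

Adding the equations of an independent system one at a time produces a strictly
decreasing chain of solution sets. So $b(n)$ is also a lower bound for the
lengths of the chains studied in \cite{KS}.

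Ehrenfeucht's Conjecture was originally stated for test sets. A \emph{test set}
for a language $L$ is a subset $F$ of $L$ such that any two morphisms into a
free monoid that agree on $F$ agree on $L$. The usual translation gives the
following.

\begin{cor}
For $n\geq4$, there is a language with $b(n)$ elements, over an alphabet of
$2n$ letters, whose only test set is the language itself.
\end{cor}

\begin{proof}
Let $u_R=v_R$ be the equations of Theorem~\ref{main}(ii). The alphabet consists
of the unknowns together with a barred copy of each of them. The language
consists of the $u_R\overline{v_R}$. Given $R$, consider two morphisms. The
first acts as $h_R$ on the unknowns and erases the barred copies. The second
acts as $h_R$ on the barred copies and erases the unknowns. They agree on
$u_S\overline{v_S}$ iff $S\neq R$.
\end{proof}

\begin{rem}
Our equations are long. Theorem~\ref{switch} turns guarded strings of size $T$
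into guarded strings of size $T(kT+m+2)$, and we apply it $k$ times. So the
lengths are doubly exponential in $n$.
\end{rem}

\begin{ques}
Are there independent systems of exponential size whose equations have length
polynomial in $n$?
\end{ques}

\section{Coda}
We obtained two kinds of independent systems by computing in the group that
surrounds the strings. With three unknowns, a single inverse is absorbed by a
neighbouring factor. With many unknowns, the Telescope Lemma absorbs any number
of inverses, and this makes witness-free disjunctions of any length available.

The second construction depends on the fact that guards take only the values
$0$ and $1$. This is what allows us to guard a block by guarding each of its
letters. With $m$ guards we cannot distinguish more than $2^m$ states, so the
method, as it stands, stops short of $2^n$ equations. The following questions
remain.

\begin{ques}\label{bounded}
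Let $n\geq4$. Is there an independent system of more than $2^n$ equations in
$n$ unknowns? Is the size of independent systems in $n$ unknowns bounded at
all?
\end{ques}

\appendix

\section{Systems with One Unknown}\label{one}
In this appendix, equations may contain the constants $\A$ and $\B$, and they
have a single unknown. Theorem~\ref{three}, read with $x:=\A$ and $y:=\B$,
gives a solvable independent system of three such equations. We show that this
is optimal. We use two published results about an equation whose two sides are
not identical.
\begin{itemize}
\item It has either at most three or infinitely many solutions (Nowotka and
Saarela \cite{NS}).
\item If it has infinitely many solutions, then its solution set has the form
$\{\rho^j\alpha\mid j\geq0\}$, where $\rho$ is primitive (Laine and Plandowski
\cite{LP}).
\end{itemize}

\begin{theorem}
The largest solvable independent systems of equations with constants and one
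unknown have exactly three equations.
\end{theorem}

\begin{proof}
Suppose that ${\sf q}_1,\dots,{\sf q}_\ell$ is such a system, with $\ell\geq4$.
Let $\zeta_0$ solve all the equations and let $\zeta_i$ solve all but
${\sf q}_i$. These strings are pairwise distinct. So each equation has at least
four solutions, and hence infinitely many.

Let the solution sets of ${\sf q}_1$ and ${\sf q}_2$ be
$\{\rho^j\alpha\mid j\geq0\}$ and $\{\theta^j\beta\mid j\geq0\}$, with $\rho$
and $\theta$ primitive. Both sets contain $\zeta_0$ and $\zeta_3$. The longer
of these two strings arises from the shorter by prefixing a non-empty string
that is a power of both $\rho$ and $\theta$. So $\rho=\theta$. Since the two
sets have an element in common, one of them contains the other. But $\zeta_1$
lies only in the second set and $\zeta_2$ lies only in the first. This is a
contradiction.
\end{proof}

\begin{thebibliography}{99}

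\bibitem{AL85} M.~H. Albert and J.~Lawrence, \emph{A proof of Ehrenfeucht's
conjecture}, Theoret. Comput. Sci. 41 (1985), 121--123.

\bibitem{AL86} M.~H. Albert and J.~Lawrence, \emph{The descending chain
condition on solution sets for systems of equations in groups}, Proc. Edinburgh
Math. Soc. 29 (1986), 69--73.

\bibitem{CK} K.~Culik II and J.~Karhum\"aki, \emph{Systems of equations over a
free monoid and Ehrenfeucht's conjecture}, Discrete Math. 43 (1983), 139--153.

\bibitem{Guba} V.~S. Guba, \emph{Equivalence of infinite systems of equations
in free groups and semigroups to finite subsystems}, Mat. Zametki 40 (1986),
321--324.

\bibitem{HN} T.~Harju and D.~Nowotka, \emph{On the independence of equations in
three variables}, Theoret. Comput. Sci. 307 (2003), 139--172.

\bibitem{HZ} \v S.~Holub and J.~\v Zemli\v cka, \emph{Algebraic properties of
word equations}, J. Algebra 434 (2015), 283--301.

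\bibitem{KMP} J.~Karhum\"aki, F.~Mignosi and W.~Plandowski, \emph{The
expressibility of languages and relations by word equations}, J. ACM 47 (2000),
483--505.

\bibitem{KP} J.~Karhum\"aki and W.~Plandowski, \emph{On the size of independent
systems of equations in semigroups}, Theoret. Comput. Sci. 168 (1996),
105--119.

\bibitem{KS} J.~Karhum\"aki and A.~Saarela, \emph{On maximal chains of systems
of word equations}, Proc. Steklov Inst. Math. 274 (2011), 116--123.

\bibitem{LP} M.~Laine and W.~Plandowski, \emph{Word equations with one
unknown}, Internat. J. Found. Comput. Sci. 22 (2011), 345--375.

\bibitem{Markov} A.~A. Markov, \emph{Theory of Algorithms}, Trudy Mat. Inst.
Steklov 42, 1954.

\bibitem{Nielsen} J.~Nielsen, \emph{Die Isomorphismen der allgemeinen,
unendlichen Gruppe mit zwei Erzeugenden}, Math. Ann. 78 (1918), 385--397.

\bibitem{NS} D.~Nowotka and A.~Saarela, \emph{An optimal bound on the solution
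sets of one-variable word equations and its consequences}, SIAM J. Comput. 51
(2022), 1--18.

\bibitem{Saa} A.~Saarela, \emph{Systems of word equations, polynomials and
linear algebra: a new approach}, European J. Combin. 47 (2015), 1--14.

\bibitem{Visser} A.~Visser, \emph{From numbers to container strings}, arXiv
preprint, first version November 2024.

\end{thebibliography}

\end{document}
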